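\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm d}
\newcommand{\X}{\mathcal X}
\newcommand{\sw}{\mathrm{sl}}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\arabic*)},itemsep=3pt,leftmargin=*}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[The Navier-Stokes limit in critical Besov spaces]{The Navier-Stokes limit of kinetic equations\\ in critical Besov spaces: the sharp range}
\author{Claude}
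\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The incompressible Navier-Stokes equations are well posed in all the critical spaces $\dot B^{-1+3/p}_{p,q}(\R^3)$ with $p<\infty$, and for small data in $BMO^{-1}$. We determine how much of this theory is a limit of kinetic theory, for the hard-sphere Boltzmann equation and for a class of non-cutoff Boltzmann and Landau equations. If $p<9$, well-prepared data, smoothed only at the scale of the mean free path, generate unique kinetic solutions. These converge strongly to the fluid solution on its whole life span, at a polynomial rate, and the data may be large and of negative regularity. If $p>9$, and in particular in $BMO^{-1}$, this is false: there are well-prepared data tending to zero whose kinetic solutions are unbounded in $L^2_{\rm loc}$ at times of order one. The threshold comes from the focusing of the sound radiated by the flow.
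\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the derivation of fluid equations from kinetic ones, which is one of the two steps of Hilbert's sixth problem. The incompressible Navier-Stokes equations have global solutions for small data in each of the scaling-invariant spaces
\[
\dot H^{\frac12}(\R^3)\subset L^3(\R^3)\subset \dot B^{-1+\frac3p}_{p,\infty}(\R^3)\subset BMO^{-1}(\R^3),\qquad 3<p<\infty,
\]
by the theorems of Fujita and Kato, Kato, Cannone, Planchon, and Koch and Tataru \cite{FK,Kato,Can,Pla,KT}. Carrapatoso, Gallagher and Tristani \cite{CGT} asked to what extent this low regularity theory can be seen at the kinetic level. They reached the first space of the chain, on the torus and for data truncated at a frequency $\eps^{-\alpha}$ with $\alpha<1/4$, where $\eps$ is the Knudsen number. We follow the chain as far as possible. Strong convergence holds for $p<9$, with a truncation at frequency $\eps^{-1}$, and it fails for $p>9$.

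\subsection{Kinetic equations}
The density $F^\eps(t,x,v)$, with $x,v\in\R^3$, solves
\[
\partial_tF^\eps+\eps^{-1}v\cdot\nabla_xF^\eps=\eps^{-2}Q(F^\eps,F^\eps).
\]
Here $Q$ is one of the following collision operators, with $\gamma\le1$.
\begin{itemize}[leftmargin=*]
\item[--] The Boltzmann operator
\[
Q(F,G)=\int_{\R^3\times\mathbb S^2}|v-v_*|^\gamma\,\mathsf b(\cos\vartheta)\,(F_*'G'-F_*G)\,\d\varsigma\,\d v_*,
\]
where $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\varsigma$ and $\vartheta$ is the deviation angle. We allow hard spheres ($\gamma=1$, $\mathsf b$ constant; we then set $s=0$) and non-cutoff kernels ($\sin\vartheta\,\mathsf b(\cos\vartheta)\approx\vartheta^{-1-2s}$ on $(0,\pi/2]$, $0<s<1$).
\item[--] The Landau operator, for which we set $s=1$:
\[
Q(F,G)=\nabla_v\cdot\int_{\R^3}|z|^\gamma\big(|z|^2\mathrm{Id}-z\otimes z\big)\big(F_*\nabla G-G\,(\nabla F)_*\big)\,\d v_*,\qquad z=v-v_* .
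\]
\end{itemize}
We assume throughout that $\gamma+2s\ge1$. The reader may keep hard spheres in mind.

\subsection{Hydrodynamic limit}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F^\eps=\mu+\eps\mu^{1/2}f^\eps$. Then
\begin{equation}\label{kin}
\partial_tf^\eps+\eps^{-1}v\cdot\nabla_xf^\eps=\eps^{-2}Lf^\eps+\eps^{-1}\Gamma(f^\eps,f^\eps),\qquad f^\eps_{|t=0}=f^\eps_\ini,
\end{equation}
with $\Gamma(f_1,f_2)=\mu^{-1/2}Q(\mu^{1/2}f_1,\mu^{1/2}f_2)$ and $Lf=\Gamma(\mu^{1/2},f)+\Gamma(f,\mu^{1/2})$. The orthogonal projector onto $\Ker L$ is
\begin{equation}\label{P0}
\P_0f=\Big(\rho+u\cdot v+\theta\,\frac{|v|^2-3}2\Big)\mu^{\frac12},
\end{equation}
and $\P_0^\perp=\mathrm{Id}-\P_0$. We call $f$ \emph{microscopic} if $\P_0f=0$. We call it \emph{well prepared} if $\Div u=0$ and $\rho+\theta=0$; this puts no condition on $\P_0^\perp f$. The limit system is
\begin{equation}\label{NSF}\tag{NSF}
\partial_tu+u\cdot\nabla u-\nu_1\Delta u=-\nabla P,\quad
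\partial_t\theta+u\cdot\nabla\theta-\nu_2\Delta\theta=0,\quad \Div u=0,\quad\rho=-\theta .
\end{equation}
Its coefficients are $\nu_1=-\frac1{10}\sum\la L^{-1}\mathbf A_{ij},\mathbf A_{ij}\ra$ and $\nu_2=-\frac2{15}\sum\la L^{-1}\mathbf B_i,\mathbf B_i\ra$, where
\[
\mathbf A=\Big(v\otimes v-\frac{|v|^2}3\mathrm{Id}\Big)\mu^{\frac12},\qquad \mathbf B=\frac{|v|^2-5}2\,v\,\mu^{\frac12}.
\]
We identify a solution of \eqref{NSF} with the function $g(t,x,v)$ given by the right side of \eqref{P0}.

\subsection{Functional framework and notation}\label{s:not}
Let $E=L^2_v$. Let $E_+$ be the space with norm $\|h\|_{E_+}^2=\|h\|_E^2-\la Lh,h\ra$, and let $E_-$ be its dual. The space $E_+$ is the space $H^{s,*}_v$ of \cite{CGT}, where references for the following classical facts are collected (see in particular \cite{Guo02,GS}):
\begin{gather}
-\la Lh,h\ra\gtrsim\|\P_0^\perp h\|_{E_+}^2,\qquad \|\la v\ra^{\frac12}h\|_E\lesssim\|h\|_{E_+},\label{coer}\\
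\|\Gamma(h_1,h_2)\|_{E_-}\lesssim\|h_1\|_E\|h_2\|_{E_+}.\label{tri}
\end{gather}
The assumption $\gamma+2s\ge1$ gives the second inequality in \eqref{coer}. The symmetrized operator $\Gamma_{\rm sym}$ takes microscopic values. For $g\in\Ker L$ one has $\Gamma(g,g)=-\frac12L(\mu^{-1/2}g^2)\in E$.

For $3<p<\infty$ we use the $E$-valued Besov norms
\[
\|f\|_{\dot B^{-1+3/p}_{p,q}}=\big\|\,t^{\frac12-\frac3{2p}}\|e^{t\Delta}f\|_{L^p_xE}\big\|_{L^q(\R^+,\d t/t)} .
\]
We recall the theory of \eqref{NSF} in these spaces \cite{Can,Pla,BCD}. Let $f_\ini$ be well prepared, let $g$ be the mild solution with datum $\P_0f_\ini$, and set
\[
\omega(t)=\sup_{0<t'\le t}\,t'^{\frac12-\frac3{2p}}\big(\|e^{t'\Delta}f_\ini\|_{L^p_xE}+\|g(t')\|_{L^p_xE}\big).
\]
If $f_\ini$ is small in $\dot B^{-1+3/p}_{p,\infty}$, then $g$ is global and $\omega(\infty)\lesssim\|f_\ini\|_{\dot B^{-1+3/p}_{p,\infty}}$. If $f_\ini\in\dot B^{-1+3/p}_{p,q}$ with $q<\infty$, then $g$ exists on a maximal interval $[0,T^\star)$, on which $\omega$ is finite, and $\omega(0^+)=0$. In both cases parabolic regularity gives
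\begin{equation}\label{smooth}
\|\partial_t^i\nabla_x^jg(t)\|_{L^r_xE_+}\le\Phi(\omega(t))\,t^{-\frac12+\frac3{2r}-i-\frac j2},\qquad p\le r\le\infty .
\end{equation}
The letter $\Phi$ denotes nondecreasing functions with $\Phi(0^+)=0$, which may change from line to line. Only finitely many $i,j$ will be used.

We say that $f$ belongs to the class $\mathcal U$ if, for each bounded interval $I$ of its time domain, its norms in $L^\infty(I;H^2(K;E))\cap L^2(I;H^2(K;E_+))$ on the unit cubes $K$ are finite and tend to zero as $K$ goes to infinity. We fix a real radial function $\psi\in C_c^\infty(\R^3)$ equal to $1$ near the origin. The symbol $\partial^n$ stands for any $x$-derivative of order $n$, and $c=\sqrt{5/3}$ is the speed of sound.

\subsection{State of the art}
For weak solutions, the program of Bardos, Golse and Levermore \cite{BGL} was completed by Golse and Saint-Raymond \cite{GSR} and by Levermore and Masmoudi \cite{LM}. It leads to Leray solutions and requires data of finite energy.

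For strong solutions, the limit has been justified by asymptotic expansions \cite{DEL,Guo06}, by hypocoercivity \cite{Bri}, and by the spectral method of Bardos and Ukai \cite{BU}; see also \cite{CRT,GL}. Gallagher and Tristani \cite{GT} treated large data by a fixed point around the fluid solution. These works use spaces embedded in $L^\infty_x$, and \cite{CGT} lowers the regularity of the limit to $H^{1/2}(\mathbb T^3)$. For recent work on the Cauchy problem near equilibrium we refer to \cite{CSZ}. We know of no earlier kinetic limit for data in critical spaces of negative regularity.

The difficulty is that sound waves behave badly in $L^p$ when $p\ne2$. This is visible in the Green functions of Hoff and Zumbrun \cite{HZ} and of Liu and Yu \cite{LY}. It also limits the theory of the compressible Navier-Stokes equations. There, Danchin and He \cite{DH} justify the incompressible limit for $p\le4$, keeping the low acoustic frequencies in an $L^2$ space, and Guo, Song and Yang \cite{GSY} obtain global solutions for $p<6$.

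\subsection{Main results}

\begin{theo}\label{th1}
Let $6<p<9$ and $\sigma=\frac{9-p}{8p}$. There is $\eta>0$ with the following property. Let $f_\ini$ be well prepared, let $g$ be the solution of \eqref{NSF} with datum $\P_0f_\ini$, and let $f_\ini^\eps=\psi(\eps D_x)f_\ini$. Assume one of the following.
\begin{enumerate}
\item $\|f_\ini\|_{\dot B^{-1+3/p}_{p,\infty}}\le\eta$, $T_0=\infty$ and $0<\eps\le1$.
\item $f_\ini\in\dot B^{-1+3/p}_{p,q}$ for some $q<\infty$, $T_0<T^\star$, and $\eps$ is small enough, depending on $f_\ini$ and $T_0$.
\end{enumerate}
Then \eqref{kin} has a unique solution $f^\eps\in\mathcal U$ up to time $T_0$, and
\begin{equation}\label{rate}
\sup_{x_0\in\R^3}\|f^\eps-g\|_{L^2([t,2t];L^\infty(B(x_0,t/\eps);E_+))}\le C\Big(\frac{\eps^2}t\Big)^{\sigma},\qquad \eps^2\le t\le \frac{T_0}2 .
\end{equation}
The constant $C$ does not depend on $\eps$ or $t$. In case \textnormal{(1)} it does not depend on $f_\ini$ either.
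\end{theo}

\begin{theo}\label{th2}
Let $9<p<\infty$, and fix $\mathsf e\in E^3$ with $\P_0\mathsf e=v\mu^{1/2}$. There are divergence-free Schwartz vector fields $u^\eps_\ini$, with Fourier support in $\{|k|\le\eps^{-1/2}\}$, such that
\[
\|u^\eps_\ini\|_{\dot B^{-1+3/p}_{p,1}}\xrightarrow[\eps\to0]{}0
\]
and the following holds. For small $\eps$, equation \eqref{kin} with datum $f^\eps_\ini=u^\eps_\ini(x)\cdot\mathsf e(v)$ has a unique solution $f^\eps\in\mathcal U$ on $[0,2]$, and
\[
\|\P_0f^\eps\|_{L^2([1,2]\times B(0,1);E)}\xrightarrow[\eps\to0]{}\infty .
\]
\end{theo}

\begin{rem}
The spaces increase with $p$, so Theorem~\ref{th1} covers every $p<9$, that is, every critical regularity above $-2/3$. It applies to arbitrary well-prepared data in $\dot H^{1/2}$ or $L^3$, to small homogeneous data of degree $-1$, and to data of locally infinite energy. The microscopic part of the datum need not tend to zero. At fixed $\eps$, case (1) also says that the kinetic solution approaches the fluid one as $t\to\infty$.
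\end{rem}

\begin{rem}
The data of Theorem~\ref{th2} are well prepared and unchanged by $\psi(\eps D_x)$. They tend to zero in $BMO^{-1}$, and the corresponding Navier-Stokes solutions are global and tend to zero uniformly on $\{t\ge1\}$. Hence for $p>9$, and in the space of Koch and Tataru, small data do not even give a bound uniform in $\eps$. If $\mathsf e$ is bounded and compactly supported, then $F^\eps_{|t=0}\ge0$ for small $\eps$.
\end{rem}

\begin{rem}
We do not decide the endpoint $p=9$. The large part of the solution in Theorem~\ref{th2} oscillates in time, so the theorem does not exclude convergence in the sense of distributions. The condition $\gamma+2s\ge1$ leaves out inverse power laws and the Coulomb case; it provides the finite propagation speed on which the proof rests.
\end{rem}

\subsection{Sketch of the proof and plan of the paper}
We rescale so that $\eps=1$. As in \cite{GT,CGT}, we solve by a fixed point the equation for the difference between the kinetic and fluid solutions. The new point is the norm. At times of order $T$ we cut space into cubes of side $T$, which is the distance travelled by sound. In each cube we use the energy norm, which the linear flow respects, and the $L^2_tL^\infty_x$ norm, which the Strichartz estimate controls for sound. We then sum over the cubes in $\ell^p$. This is an acoustic counterpart of the parabolic boxes of \cite{KT}. The use of Strichartz estimates at low Mach number follows Desjardins and Grenier \cite{DG}.

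The number $9$ arises as follows. The stress $u\otimes u$ radiates sound, as in Lighthill's theory \cite{Lig}, and its $L^{p/2}$ norm at time $t$ is $t^{-1+3/p}$. A wave that survives viscosity until time $T$ has frequency at most $T^{-1/2}$. At that frequency it is emitted efficiently only during its first period, $t\lesssim T^{1/2}$. Its $L^2$ norm on a cube of side $T$ is therefore at most $T^{-1/2}\,T^{3/(2p)}\,T^{3/2-6/p}$. The Strichartz estimate gains $T^{-1/2}$, which leaves $T^{1/2-9/(2p)}$. For Theorem~\ref{th2} we saturate this bound by modulating an oscillating shear flow along concentric spheres.

Section~\ref{s:pre} recalls the spectral theory. Section~\ref{s:proof} deduces both theorems from three propositions, which are proved in Sections~\ref{s:op}, \ref{s:source} and~\ref{s:focus}. Appendix~\ref{s:app} contains the energy estimates.

\section{Preliminaries}\label{s:pre}

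From now on we work in \emph{kinetic units}: $f(t,x,v)=\eps f^\eps(\eps^2t,\eps x,v)$. This change of variables preserves \eqref{NSF}, the critical Besov norms and the $L^2_tL^\infty_x$ norm. Let $\Lambda=L-v\cdot\nabla_x$ and $U(t)=e^{t\Lambda}$. Equation \eqref{kin} becomes
\begin{equation}\label{duh}
f=U(t)f_0+\Psi[f,f],\qquad \Psi[f_1,f_2]=U*\Gamma_{\rm sym}(f_1,f_2),
\end{equation}
where $U*S(t)=\int_0^tU(t-t')S(t')\,\d t'$. We write $\widehat\Lambda(k)=L-iv\cdot k$. The following statement is due to Ellis and Pinsky \cite{EP} for hard spheres and to Yang and Yu \cite{YY} in the other cases. The bounds in $E_\pm$ are those of Gervais and Lods \cite[Theorem 1.6, Lemmas 4.8 and 4.9]{GL}; see also \cite[Section 2 and Proposition 4.2]{CGT}.

\begin{prop}\label{spec}
There are $c_0>0$, a function $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $0$, and, for $k\neq0$ in a ball containing its support, spectral projectors $\mathcal P_\sw(k)$, $\mathcal P_\pm(k)$ of $\widehat\Lambda(k)$, of ranks $3$ and $1$, with the following properties.
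\begin{enumerate}
\item They are smooth functions of $(|k|,k/|k|)$ up to $|k|=0$, with values in $\mathscr L(E_-,E_+)$. At $|k|=0$ they are the orthogonal projectors onto the eigenspaces of $\P_0(v\cdot k/|k|)$ in $\Ker L$, for the eigenvalues $0$ and $\mp c$.
\item One has $\widehat\Lambda\mathcal P_\sw=|k|^2\mathcal M$ and $\widehat\Lambda\mathcal P_\pm=(\pm ic|k|+|k|^2m_\pm)\mathcal P_\pm$, where $\mathcal M$ and $m_\pm$ are smooth in the same sense. The numbers $m_\pm$, and the eigenvalues of $\mathcal M$ on the range of $\mathcal P_\sw$, have real part at most $-2c_0$.
\item Set $\widehat U^\star=\chi\, e^{t\widehat\Lambda}\mathcal P_\star$ for $\star\in\{\sw,+,-\}$, and $U^\sharp=U-U^\sw-U^+-U^-$. Uniformly in $k\in\R^3$,
\begin{equation}\label{sharp}
\|\widehat U^\sharp(t,k)\|_{E\to E}\lesssim e^{-c_0t},\qquad
\|\widehat U^\sharp h_0+\widehat U^\sharp*S\|_{L^2_tE_+}\lesssim\|h_0\|_E+\|S\|_{L^2_tE_-}.
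\end{equation}
\end{enumerate}
\end{prop}

The smoothness in (1) and (2) is a consequence of analytic perturbation theory. Indeed, by \eqref{coer} the map $k\mapsto\widehat\Lambda(k)$ is affine with values in $\mathscr L(E_+,E_-)$, and the eigenvalues $0,\pm c$ are distinct. We call $U^\sw$ the \emph{slow} part of $U$. Property (1) implies
\begin{equation}\label{gain}
\|\mathcal P_\star(k)\P_0^\perp\|_{E_-\to E_+}\lesssim|k| ,
\end{equation}
so a microscopic source is as good as a source carrying one derivative.

\section{Proof of the theorems}\label{s:proof}

\subsection{The functional spaces}
In this section and the next, unless further specified,
\begin{equation}\label{param}
6<p<10,\qquad0<\sigma\le\tfrac1{16},\qquad3\sigma<\tfrac6p-\tfrac12 .
\end{equation}
We work on a time interval $[0,\bar t\,]$ with $1\le\bar t\le\infty$. The letters $T,T'$ denote dyadic numbers $1,2,4,\dots$ not exceeding $\bar t$. We set $I_1=[0,2]$ and $I_T=[T,2T]$ for $T\ge2$, always intersected with $[0,\bar t\,]$. Let $\mathcal K_T$ be the standard tiling of $\R^3$ by cubes of side $T$. For $K\in\mathcal K_T$ or $K=\R^3$, and for $V\in\{E_-,E,E_+\}$, define
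\begin{gather*}
|h|_{T,K,V}=\sum_{j=0}^2T^{\frac{j-1}2}\|\nabla_x^jh\|_{L^2(K;V)},\qquad
\|h\|_{Z_T(K)}=\|h\|_{L^2(I_T;L^\infty(K;E_+))},\\
\|h\|_{Y_T(K)}=\big\||h|_{T,K,E}\big\|_{L^\infty(I_T)}+\big\||\P_0^\perp h|_{T,K,E_+}\big\|_{L^2(I_T)} .
\end{gather*}
Sobolev's inequality at scale $T^{1/2}$ reads
\begin{equation}\label{sob}
\|h\|_{L^\infty(K;V)}\lesssim T^{-\frac14}|h|_{T,K,V}.
\end{equation}
We denote by $\|h\|_{Y_T}$ and $\|h\|_{Z_T}$ the $\ell^p$ norms of these quantities over $K\in\mathcal K_T$. In the same way, $\|h\|_{\ell^pL^q_TL^\infty V}$ is the $\ell^p$ norm of $\|h\|_{L^q(I_T;L^\infty(K;V))}$. The fixed point takes place in the Banach space $\X$ with norm
\[
\|h\|_\X=\sup_T\big(T^{2\sigma}\|h\|_{Y_T}+T^\sigma\|h\|_{Z_T}\big).
\]

We look for $f$ in the form $b+\delta$, where the background $b$ is given. Then \eqref{duh} reads
\begin{equation}\label{eqdelta}
\delta=\mathcal S+2\Psi[b,\delta]+\Psi[\delta,\delta],\qquad \mathcal S=U(t)f_0+\Psi[b,b]-b .
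\end{equation}
Set $\|b\|_{G_T}=\sum_{j\le2}T^{\frac{1+j}2}\|\nabla_x^jb\|_{\ell^pL^\infty_TL^\infty E_+}$. We say that $b$ is \emph{admissible with constant $\beta$} if it satisfies one of the conditions
\begin{align}
\|b\|_{G_T}+T^{\frac12-\frac3{2p}}\|b\|_{L^\infty(I_T;L^p_xE_+)}&\le\beta&&\text{for all }T,\label{adm1}\\
\|b\|_{G_T}&\le\beta\,(T/\bar t\,)^{\frac16}&&\text{for all }T,\label{adm2}
\end{align}
or is the sum of two functions, one of each kind. By Sobolev's inequality on boxes of duration $T$ and side $T^{1/2}$, the left side of \eqref{adm1} is $O(\beta)$ as soon as
\begin{equation}\label{adm3}
\|\partial_t^i\nabla_x^jb(t)\|_{L^p_xE_+}\le\beta\la t\ra^{-\frac12+\frac3{2p}-i-\frac j2}\qquad(i\le1,\ j\le3,\ t\le\min(2T,\bar t\,)).
\end{equation}

\subsection{The fixed point}

\begin{prop}\label{bil}
Let $b$ be admissible with constant $\beta$. Uniformly in $\bar t$:
\begin{enumerate}
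\item $\|\Psi[\delta_1,\delta_2]\|_\X\lesssim\|\delta_1\|_\X\|\delta_2\|_\X$.
\item $\|\Psi[b,\delta]\|_\X\lesssim\beta\|\delta\|_\X$.
\item If $J\subset I_T$ is an interval of length at most $\tau T$, with $\tau\le1$, then
\[
\|\mathbf 1_J\Psi[b,\mathbf 1_J\delta]\|_\X\lesssim\beta\big(\tau^{\frac14}+T^{-\frac12}\big)\|\delta\|_\X .
\]
\end{enumerate}
\end{prop}

\begin{lem}\label{fix}
There is $\eta_0>0$ such that \eqref{eqdelta} has a solution with $\|\delta\|_\X\le C\|\mathcal S\|_\X$ in each of the following situations.
\begin{enumerate}
\item The background is admissible with constant $\eta_0$, and $\|\mathcal S\|_\X\le\eta_0$.
\item One has $\bar t=T_0\eps^{-2}$, the background is admissible with constant $\beta$, and its restriction to $[0,t_0\eps^{-2}]$ is admissible with constant $\eta_0$. Moreover $\eps$ and $\|\mathcal S\|_\X$ are small enough in terms of $T_0,t_0,\beta$. In this case $C$ depends on $T_0,t_0,\beta$.
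\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal L=2\Psi[b,\cdot]$. By Proposition~\ref{bil}(1) and the contraction principle, it suffices to bound $(\mathrm{Id}-\mathcal L)^{-1}$ on $\X$. In the first case $\|\mathcal L\|\le1/2$. In the second, let $J_0=[0,t_0\eps^{-2}]$ and cut the rest of $[0,\bar t\,]$ into intervals $J_1,\dots,J_N$ as in Proposition~\ref{bil}(3). If $\tau$ and $\eps$ are small in terms of $\beta$ and $t_0$, then $\|\mathbf 1_{J_i}\mathcal L\mathbf 1_{J_i}\|\le1/2$ for all $i$, and $N$ is bounded independently of $\eps$. The operator $\mathcal L$ has norm $O(\beta)$, and by causality it is block triangular for this partition. We invert $\mathrm{Id}-\mathcal L$ one block at a time.
\end{proof}

The function $f=b+\delta$ belongs to $\mathcal U$. By \eqref{sob},
\begin{equation}\label{mach}
\|f\|_{L^\infty_{t,x}E}\lesssim\sup_TT^{-\frac12}\|b\|_{G_T}+\|\delta\|_\X .
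\end{equation}
When this quantity is small, $f$ is the only solution in $\mathcal U$, by Lemma~\ref{uniq}.

\subsection{Proof of Theorem~\ref{th1}}
Let $\tilde g$ be the fluid solution in kinetic units, and let $\bar t=T_0\eps^{-2}$. Take $T_1=\infty$ in case (1), and fix $T_1\in(T_0,T^\star)$ in case (2). We write
\[
\Omega_T=\Phi\big(\omega(\min(3\eps^2T,T_1))\big).
\]
The exponents of the theorem satisfy \eqref{param}, and $\frac12-\frac9{2p}=-4\sigma$.

\begin{prop}\label{source}
There is a corrector $g_1$, with $\|g_1\|_{L^\infty(I_T\times\R^3;E_+)}\le\Omega_TT^{-1}$, such that the background $b(t)=\tilde g(t+1)+g_1(t)$ satisfies \eqref{adm3} with $\beta=\Omega_T$, and
\[
\|\mathcal S\|_{Y_T}+\|\mathcal S\|_{Z_T}\le\Omega_T\,T^{-3\sigma}.
\]
\end{prop}

In particular $\|\mathcal S\|_\X\lesssim\sup_T\Omega_TT^{-\sigma}$. In case (1) all the $\Omega_T$ are small, and Lemma~\ref{fix}(1) applies. In case (2) the $\Omega_T$ are bounded, and they are small when $\eps^2T$ is small. Hence $\sup_T\Omega_TT^{-\sigma}\to0$ as $\eps\to0$, and Lemma~\ref{fix}(2) applies. In both cases the right side of \eqref{mach} is small. This proves existence and uniqueness.

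On $I_T\cap[1,\infty)$ we have $f-\tilde g=\delta+O(T^{-1})$ in $L^\infty_{t,x}E_+$, by \eqref{smooth}. So on each cube of $\mathcal K_T$ the $L^2_tL^\infty_xE_+$ norm of $f-\tilde g$ is $O(T^{-\sigma})$. In the original units this is \eqref{rate}. \qed

\subsection{Proof of Theorem~\ref{th2}}
By embedding we may assume $9<p<10$. Set
\[
\kappa=\frac1{10}\Big(\frac12-\frac9{2p}\Big)\in\Big(0,\frac1{200}\Big),\qquad\sigma=\frac\kappa{10},\qquad R=\eps^{-2},\qquad\bar t=2R .
\]
Then \eqref{param} holds.

\begin{prop}\label{focus}
Let $M\ge1$. For small $\eps$ there are a divergence-free Schwartz field $u_0$ with Fourier support in $\{|k|\le\eps^{1/2}\}$, a point $x_0$, and a background $b=b_1+W$ with the following properties, where $f_0=u_0\cdot\mathsf e$.
\begin{enumerate}
\item $\|u_0\|_{\dot B^{-1+3/p}_{p,1}}\le C_M\eps^{9\kappa}$, and $b_1$ satisfies \eqref{adm1} with $\beta=C_M\eps^{9\kappa}$.
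\item $W$ satisfies \eqref{adm2} with $\beta=C_M$.
\item $\|\mathcal S\|_\X\le C_M\eps^{\kappa/2}$.
\item $\eps^{3/2}\|\P_0b\|_{L^2([R,2R]\times B(x_0,1/\eps);E)}\ge c_1M$, where $c_1>0$ does not depend on $M$ or $\eps$.
\end{enumerate}
\end{prop}

We translate so that $x_0=0$. The restriction of $W$ to $[0,t_0R]$ satisfies \eqref{adm2} with constant $C_Mt_0^{1/6}$. For fixed $M$ and small $\eps$, Lemma~\ref{fix}(2) therefore gives a solution $f=b+\delta$ with $\|\delta\|_\X\to0$. It is unique by \eqref{mach}. The ball $B(0,1/\eps)$ meets boundedly many cubes of $\mathcal K_T$ for $T\approx R$, so $\delta$ contributes $o(1)$ to the norm in (4). In the original units,
\[
\liminf_{\eps\to0}\|\P_0f^\eps\|_{L^2([1,2]\times B(0,1);E)}\ge c_1M .
\]
We conclude by letting $M=M(\eps)$ tend to infinity slowly enough. \qed

\section{Some results on the operators $U$ and $\Psi$}\label{s:op}

Given $T\ge4$, we call the times $t'\le T/2$ \emph{old} and the times in $(T/2,2T]$ \emph{recent}. If $T\le2$, all times are recent. The index $m$ equals $1$ when the datum or source is assumed microscopic, and $0$ otherwise.

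\subsection{Estimates in the whole space}
The first lemma is proved in Appendix~\ref{s:app}.

\begin{lem}\label{energy}
Let $\partial_th=\Lambda h+S$ on $[t_0,t_1]$, with $h(t_0)=h_0$ and $\P_0S=0$. Then
\[
\|h\|_{L^\infty_tL^2_xE}+\|\P_0^\perp h\|_{L^2_{t,x}E_+}\lesssim\|h_0\|_{L^2_xE}+\|S\|_{L^2_{t,x}E_-}.
\]
Suppose that $h_0$ and $S$ are supported in a set $A\subset\R^3_x$. Then the left side, restricted to $\{\mathrm{dist}(x,A)\ge d\}$, obeys the same bound with an extra factor $e^{C(t_1-t_0)-c_2d}$, for some $c_2>0$.
\end{lem}

Let $\Delta_\lambda$ denote the Littlewood-Paley projector at the dyadic frequency $\lambda$.

\begin{lem}\label{disp}
The kernel of $U^\sw(t)\partial^n(\P_0^\perp)^m$ has norm $O\big((\la t\ra^{1/2}+|x|)^{-3-n-m}\big)$ in $\mathscr L(E_-,E_+)$. Consequently, unless $n=m=0$ and $r=\infty$,
\begin{equation}\label{slow}
\|U^\sw(t)\partial^n(\P_0^\perp)^mh\|_{L^\infty_xE_+}\lesssim\la t\ra^{-\frac{n+m}2-\frac3{2r}}\|h\|_{L^r_xE_-}.
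\end{equation}
Moreover, if $\P_0S=0$,
\begin{equation}\label{stri}
\|\Delta_\lambda(U^\pm h_0+U^\pm*S)\|_{L^2_tL^\infty_xE_+}\lesssim\lambda^{1-2\sigma}\big(\|\Delta_\lambda h_0\|_{L^2_xE}+\|\Delta_\lambda S\|_{L^2_{t,x}E_-}\big).
\end{equation}
\end{lem}

\begin{proof}
Write $e^{t|k|^2\mathcal M}\mathcal P_\sw$ as a Cauchy integral. By Proposition~\ref{spec}, the derivatives of order $j$ of the symbol are $O(|k|^{n+m-j}e^{-c_0|k|^2\la t\ra})$. A dyadic decomposition in $k$ gives the kernel bound, and H\"older's inequality gives \eqref{slow}.

Let $\frac1q=\frac12-2\sigma$. The Strichartz estimate \cite{GV}, whose proof applies to Hilbert-valued functions, states that
\[
\|e^{\pm ict|D|}\Delta_\lambda h\|_{L^q_tL^\infty_x}\lesssim\lambda^{\frac32-\frac1q}\|\Delta_\lambda h\|_{L^2_x}.
\]
On $J_l=[l\lambda^{-2},(l+1)\lambda^{-2}]$, H\"older's inequality turns this into an $L^2_tL^\infty_x$ bound with constant $\lambda^{1-2\sigma}$. Write $\widehat U^\pm(t)=e^{\pm ict|k|}\mathsf m_t(k)$. For $|k|\approx\lambda$ and $t\in J_l$, both $\mathsf m_t$ and $\lambda^{-2}\partial_t\mathsf m_t$ are $O(e^{-c_3l})$ in $\mathscr L(E_-,E_+)$, for some $c_3>0$. We express $\mathsf m_t$ as its value at $l\lambda^{-2}$ plus the integral of its derivative, and use Minkowski's inequality. This gives
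\[
\|U^\pm\Delta_\lambda h\|_{L^2(J_l;L^\infty_xE_+)}\lesssim e^{-c_3l}\lambda^{1+m-2\sigma}\|\Delta_\lambda h\|_{L^2_xE_-},
\]
where we used \eqref{gain} if $m=1$. The bound for $h_0$ follows. For the source, the norm on $J_l$ is at most a constant times
\[
\sum_{l'\le l}e^{-c_3(l-l')}\lambda^{2-2\sigma}\|\Delta_\lambda S\|_{L^1(J_{l'};L^2_xE_-)}.
\]
We conclude by the Cauchy-Schwarz inequality on $J_{l'}$ and Young's inequality in $l$.
\end{proof}

If $h$ is given by Duhamel's formula, let $h^\sw$ be the function obtained by replacing $U$ with $U^\sw$. Set
\[
[h]_T=\|h\|_{Y_T(\R^3)}+T^{-\sigma}\|h-h^\sw\|_{Z_T(\R^3)} .
\]

\begin{lem}\label{whole}
Let $\partial_th=\Lambda h+\partial^nS$ for $t\ge t_0$, with $h(t_0)=\partial^nh_0$ and $\P_0S=0$. Extend $h$ by zero for $t<t_0$.
\begin{enumerate}
\item One has $[h]_T\lesssim|\partial^nh_0|_{T,\R^3,E}+\big\||\partial^nS|_{T,\R^3,E_-}\big\|_{L^2(t_0,2T)}$.
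\item If $t_0$ is old and $S$ vanishes at recent times, then
\begin{align*}
[h]_T\lesssim{}& T^{-\frac{1+n+m}2}\|h_0\|_{L^2_xE}+T^{-1-\frac n2}\|S\|_{L^1_tL^2_xE_-}\\
&+e^{-c_0T/4}\big(\|h_0\|_{H^{n+2}_xE}+\|S\|_{L^2_tH^{n+2}_xE_-}\big).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the $Y_T$ bound is Lemma~\ref{energy} applied to the derivatives of $h$. The $Z_T$ norm of the $U^\sharp$ part is bounded by \eqref{sharp} and \eqref{sob}. For $U^\pm$ we sum \eqref{stri} over $\lambda$, using
\[
\sum_\lambda\lambda^{1-2\sigma}\|\Delta_\lambda w\|_{L^2_xV}\lesssim\sum_\lambda\frac{\lambda^{1-2\sigma}T^{\frac12}}{1+T\lambda^2}\,|w|_{T,\R^3,V}\lesssim T^\sigma|w|_{T,\R^3,V}.
\]
For (2), we apply (1) from time $T$, so it suffices to bound $|h(T)|_{T,\R^3,E}$. For $U^\sw$ and $U^\pm$ we use Plancherel's theorem, \eqref{gain}, and $|k|^je^{-c_0|k|^2T/2}\lesssim T^{-j/2}$. The remaining part is $U^\sharp(T/2)h(T/2)$, which is bounded by \eqref{sharp} and Lemma~\ref{energy}.
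\end{proof}

Sources that are not microscopic are treated as superpositions of data: Lemmas~\ref{energy} and~\ref{whole} apply to $U(t-t')\partial^nS(t')$, and we integrate in $t'$.

\subsection{Estimates on acoustic cubes}
Let $(\phi_K)_{K\in\mathcal K_T}$ be a partition of unity with $\phi_K$ supported in the doubled cube $2K$ and $|\nabla^j\phi_K|\lesssim T^{-j}$. Given $h=U\partial^nh_0+U*\partial^nS$, let $h_K$ be obtained by replacing $h_0,S$ with $\phi_Kh_0,\phi_KS$. This preserves the property of being microscopic. We claim that
\begin{equation}\label{loc}
\|h\|_{Y_T}\lesssim\big\|\|h_K\|_{Y_T(\R^3)}\big\|_{\ell^p}+e^{-T}\|d_K\|_{\ell^p},
\end{equation}
and that the same holds for $Z_T$. Here $d_K$ is the sum of $\|\phi_Kh_0\|_{H^{n+2}_xE}$ and of the norm of $\phi_KS$ in $L^2(0,2T;H^{n+2}_xE_-)$, or in $L^1(0,2T;H^{n+2}_xE)$ if $S$ is not microscopic.

Indeed, by Lemma~\ref{energy} and \eqref{sob}, the $Y_T$ and $Z_T$ norms of $h_K$ on a cube at distance $d$ from $2K$ are $O(T^Ce^{CT-c_2d}d_K)$. If $C_0$ is large, the sum of these factors over the cubes with $d\ge C_0T$ is $O(e^{-T})$. The number of other cubes is bounded, and Young's inequality gives \eqref{loc}. In the two proofs below, the exponentially small terms of \eqref{loc} and Lemma~\ref{whole}(2) are dominated by the stated bounds, and we omit them.

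\begin{prop}\label{A}
Let $3<r\le p$ and $h=U\partial^nh_0+U*\partial^nS$. Let $m=0$, or let $m=1$ if $h_0$ and $S$ are microscopic. Set $\|w\|_{r,T}=\sum_{j\le n+2}T^{j/2}\|\nabla^jw\|_{L^r_xE}$, where $E$ may be replaced with $E_-$ for the source if $m=1$. Then
\[
\|h\|_{Y_T}+\|h\|_{Z_T}\lesssim T^{1-\frac3r-\frac{n+m}2+\sigma}\Big(\|h_0\|_{r,1}+\sum_{T'\le T}T'\sup_{I_{T'}}\|S\|_{r,T'}\Big).
\]
\end{prop}

\begin{proof}
H\"older's inequality gives $\|w\|_{L^2(2K)}\lesssim T^{\frac32-\frac3r}\|w\|_{L^r(2K)}$. We split $S$ into its old and recent parts. By Lemma~\ref{whole}, the contribution of an old time to $[h_K]_T$ carries the factor
\[
T^{-\frac{1+n+m}2}\,T^{\frac32-\frac3r}=T^{1-\frac3r-\frac{n+m}2}.
\]
At recent times, $|\partial^n(\phi_KS)|_{T,\R^3,V}$ is at most $T^{1-\frac3r-\frac n2}$ times the norm $\|S\|_{r,T}$ taken on $2K$. Its $L^1_t$ norm (if $m=0$) or $L^2_t$ norm (if $m=1$) costs a further $T^{1-m/2}$, which gives the same bound.

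For $\|h_K^\sw\|_{Z_T(\R^3)}$ we use \eqref{slow}. An old time contributes the factor $T^{\frac12-\frac3{2r}-\frac{n+m}2}$. At recent times we let $\partial^n$ act on $\phi_KS$ and use Young's inequality in time, with
\[
\int_0^{2T}\la t\ra^{-\frac m2-\frac3{2r}}\,\d t\lesssim T^{1-\frac m2-\frac3{2r}}.
\]
This gives the same factor. It is acceptable because $\frac12-\frac3{2r}\le1-\frac3r$.

Finally we sum over $K$ in $\ell^r\subset\ell^p$. Only $L^1_t$ and $L^2_t$ norms of the source occur, so Minkowski's inequality allows us to sum over $K$ first.
\end{proof}

For rough sources we set
\[
\|S\|_{N_T}=\Big\|\,\big\||S|_{T,K,E_-}\big\|_{L^2(I_T)}\Big\|_{\ell^{p/2}(\mathcal K_T)},\qquad
\mathcal N_T=\sum_{T'\le T}\Big(\frac{T'}T\Big)^{\frac6p-\frac12}\|S\|_{N_{T'}} .
\]

\begin{prop}\label{B}
Let $\P_0S=0$. Then $\|U*S\|_{Y_T}\lesssim\mathcal N_T$ and $\|U*S\|_{Z_T}\lesssim T^\sigma\mathcal N_T+\sum_{T'\le T}z_{T'}$, where
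\[
z_{T'}=\begin{cases}
\min\big(\log^{\frac12}(2T)\,\|S\|_{\ell^pL^1_{T'}L^\infty E_-},\ T^{\frac14}\|S\|_{\ell^pL^{4/3}_{T'}L^\infty E_-}\big)&\text{if }T'\ge T/2,\\[3pt]
\min\big(\|S\|_{\ell^pL^1_{T'}L^\infty E_-},\ T^{-\frac3{2p}}\|S\|_{L^p_xL^1(I_{T'};E_-)}\big)&\text{if }T'\le T/4 .
\end{cases}
\]
\end{prop}

\begin{proof}
We may assume that $S$ is supported in one interval $I_{T'}$, and we use \eqref{loc}. If $T'\ge T/2$, Lemma~\ref{whole}(1) bounds $[h_K]_T$. For $h_K^\sw$ we use \eqref{slow} with $m=1$, $r=\infty$, and Young's inequality in time. The norms of $\la t\ra^{-1/2}$ in $L^2(0,2T)$ and $L^{4/3}(0,2T)$ give the two terms of $z_{T'}$.

If $T'\le T/4$, Lemma~\ref{whole}(2) gives
\[
[h_K]_T\lesssim T^{-1}T'^{\frac12}\|S\|_{L^2(I_{T'}\times2K;E_-)}.
\]
The cube $2K$ meets $O((T/T')^3)$ cubes of $\mathcal K_{T'}$. By H\"older's inequality over these cubes, the $\ell^{p/2}$ norm of the right side is at most a constant times
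\[
\frac{T'}T\Big(\frac T{T'}\Big)^{3(\frac12-\frac2p)}\|S\|_{N_{T'}}=\Big(\frac{T'}T\Big)^{\frac6p-\frac12}\|S\|_{N_{T'}}.
\]
The kernel bound of Lemma~\ref{disp} gives, for $t\in I_T$,
\[
\|h_K^\sw(t,x)\|_{E_+}\lesssim\int_{2K}(T^{\frac12}+|x-y|)^{-4}\int_{I_{T'}}\|S(t',y)\|_{E_-}\,\d t'\,\d y .
\]
Hence $\|h_K^\sw\|_{Z_T(\R^3)}\lesssim T^{-\frac3{2r}}\|S\|_{L^r(2K;L^1(I_{T'};E_-))}$. We take $r=\infty$ or $r=p$ and sum over $K$.
\end{proof}

\subsection{Nonlinear estimates: proof of Proposition~\ref{bil}}
(1) The Gagliardo-Nirenberg inequality on $K\in\mathcal K_T$ gives
\[
\|\nabla h\|^2_{L^4(K;V)}\lesssim T^{-\frac12}\|h\|_{L^\infty(K;V)}|h|_{T,K,V}.
\]
With \eqref{tri} and Leibniz's rule, it follows that
\[
|\Gamma(\delta_1,\delta_2)|_{T,K,E_-}\lesssim\|\delta_1\|_{L^\infty(K;E)}|\delta_2|_{T,K,E_+}+|\delta_1|_{T,K,E}\|\delta_2\|_{L^\infty(K;E_+)}.
\]
We take the $L^2(I_T)$ norm. The second term is bounded by a product of a $Y_T(K)$ norm and a $Z_T(K)$ norm. So is the contribution of $\P_0\delta_2$ to the first term. For the contribution of $\P_0^\perp\delta_2$ we apply \eqref{sob} to $\delta_1$, and obtain a product of two $Y_T(K)$ norms.

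Let $\|\delta_1\|_\X=\|\delta_2\|_\X=1$ and $S=\Gamma_{\rm sym}(\delta_1,\delta_2)$. Then $\|S\|_{N_T}\lesssim T^{-3\sigma}$, so $\mathcal N_T\lesssim T^{-3\sigma}$ by \eqref{param}. Next, $\|S\|_{\ell^pL^1_{T'}L^\infty E_-}\lesssim T'^{-2\sigma}$, and therefore $\|S\|_{L^p_xL^1(I_{T'};E_-)}\lesssim T'^{\frac3p-2\sigma}$. Thus
\[
\sum_{T'\le T}z_{T'}\lesssim T^{-2\sigma}\log^{\frac12}(2T)+\sum_{T'}T'^{-2\sigma}\min\Big(1,\frac{T'^2}T\Big)^{\frac3{2p}}\lesssim T^{-\sigma}.
\]
Proposition~\ref{B} gives (1).

(2) and (3). Let $\|\delta\|_\X=1$ and $S=\Gamma_{\rm sym}(b,\delta)$. Let $J\subset I_T$ have length at most $\tau T$, with $\tau\le2$. Splitting $\delta$ as above, we have
\[
\big\||\delta|_{T,K,E_+}\big\|_{L^2(J)}\lesssim\big((\tau T)^{\frac12}+1\big)\|\delta\|_{Y_T(K)}.
\]
By Leibniz's rule and H\"older's inequality,
\begin{align*}
\|\mathbf 1_JS\|_{N_T}&\lesssim(\tau^{\frac12}+T^{-\frac12})\|b\|_{G_T}T^{-2\sigma},\\
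T^{\frac14}\|\mathbf 1_JS\|_{\ell^pL_T^{4/3}L^\infty E_-}&\lesssim\tau^{\frac14}\|b\|_{G_T}T^{-\sigma}.
\end{align*}
Proposition~\ref{B} now gives (3). With $J=I_T$, the same bounds give $\mathcal N_T\lesssim\beta T^{-2\sigma}$, and $z_{T'}\lesssim\beta T^{-\sigma}$ for $T'\ge T/2$.

It remains to treat $T'\le T/4$. Under \eqref{adm1},
\[
z_{T'}\lesssim T^{-\frac3{2p}}\|b\|_{L^2(I_{T'};L^p_xE_+)}\|\delta\|_{Z_{T'}}\lesssim\beta\,(T'/T)^{\frac3{2p}}T'^{-\sigma}.
\]
Under \eqref{adm2}, $z_{T'}\lesssim\|b\|_{G_{T'}}\|\delta\|_{Z_{T'}}\le\beta(T'/T)^{1/6}T'^{-\sigma}$. In both cases the sum over $T'$ is $O(\beta T^{-\sigma})$. \qed

\section{The source term: proof of Proposition~\ref{source}}\label{s:source}

In this section $g(t)=\tilde g(t+1)$, and $u,\theta,P$ are the corresponding fields. We fix $T$ and consider times $t\le\min(2T,\bar t\,)$. All implicit constants include a factor $\Omega_T$. Let $\mathsf q=(u\otimes u,u\theta,\theta^2,P)$, where $P=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$. By \eqref{smooth} and the Calder\'on-Zygmund theorem,
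\begin{equation}\label{gq}
\begin{aligned}
\|\partial_t^i\nabla^jg\|_{L^r_xE_+}&\lesssim\la t\ra^{-\frac12+\frac3{2r}-i-\frac j2}&&(p\le r\le\infty),\\
\|\partial_t^i\nabla^j\mathsf q\|_{L^r_x}&\lesssim\la t\ra^{-1+\frac3{2r}-i-\frac j2}&&(p/2\le r\le\infty).
\end{aligned}
\end{equation}
For $P$ and $r=\infty$ we also used Sobolev's inequality.

\subsection{The corrector}
We use the first corrector of Hilbert's expansion, as in \cite{DEL,Guo06}. Let $g_1=g_1^{\rm l}+g_1^{\rm q}$, with
\begin{align*}
g_1^{\rm l}&=L^{-1}(\mathbf A:\nabla u+\mathbf B\cdot\nabla\theta)+\nu_2\nabla\theta\cdot v\,\mu^{\frac12},\\
g_1^{\rm q}&=\tfrac12\P_0^\perp(\mu^{-\frac12}g^2)+\big(P+\tfrac13|u|^2-\theta\,u\cdot v\big)\mu^{\frac12}.
\end{align*}
The term $g_1^{\rm l}$ is a linear function of $\nabla g$ with coefficients in $E_+$. The term $g_1^{\rm q}$ is a linear function of $\mathsf q$ whose coefficients are polynomials times $\mu^{1/2}$. So \eqref{gq} gives the bounds on $g_1$ and on $b=g+g_1$ stated in the proposition.

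Since $v\cdot\nabla g=\mathbf A:\nabla u+\mathbf B\cdot\nabla\theta$, we have $Lg_1=v\cdot\nabla g-\Gamma(g,g)$. Moreover
\[
\la\mathbf A,g_1\ra=u\otimes u-\tfrac13|u|^2\mathrm{Id}-\nu_1(\nabla u+\nabla u^{\mathsf T}),\qquad
\la\mathbf B,g_1\ra=\tfrac52(u\theta-\nu_2\nabla\theta).
\]
The moments of $\partial_tg+v\cdot\nabla g_1$ against $\mu^{1/2}$, $v\mu^{1/2}$ and $\frac{|v|^2-5}2\mu^{1/2}$ are, respectively,
\[
-\partial_t\theta+\Div(\nu_2\nabla\theta-u\theta),\quad
\partial_tu+\nabla\big(P+\tfrac13|u|^2\big)+\Div\la\mathbf A,g_1\ra,\quad
\tfrac52\partial_t\theta+\Div\la\mathbf B,g_1\ra .
\]
They vanish by \eqref{NSF}. Hence
\[
(\partial_t-\Lambda)b=\Gamma(g,g)+\partial_tg_1+\P_0^\perp(v\cdot\nabla g_1).
\]
It follows that $\mathcal S=\mathcal D+\mathcal R-\mathcal W$, where
\begin{align*}
\mathcal D&=U(t)\big(f_0-g(0)-g_1^{\rm l}(0)\big),\\
\mathcal R&=U*\big(\Gamma(b,b)-\Gamma(g,g)-\partial_tg_1^{\rm l}-\P_0^\perp(v\cdot\nabla g_1)\big),\\
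\mathcal W&=U(t)g_1^{\rm q}(0)+U*\partial_tg_1^{\rm q}.
\end{align*}
We write $h\prec T^\alpha$ if $\|h\|_{Y_T}+\|h\|_{Z_T}\lesssim T^{\alpha+\sigma}$. We must show that each of the three terms is $\prec T^{\frac12-\frac9{2p}}$. Since $p>6$, the exponents $-\frac3{2p}$, $-\frac3p$ and $\frac12-\frac6p$ are all smaller than $\frac12-\frac9{2p}$.

\subsection{Contribution of the data $\mathcal D$}\label{s:data}
Let $\tilde f_\ini$ be $f_\ini$ in kinetic units, so that $f_0=\psi(D)\tilde f_\ini$. Duhamel's formula for \eqref{NSF} on $[0,1]$ writes $g(0)=\tilde g(1)$ as the heat evolution of $\P_0\tilde f_\ini$ plus the divergence of a function in $W^{4,p/2}_x$. This function is bounded in $W^{4,p/2}_x$ by \eqref{smooth}, because $t^{-1+3/p}$ is integrable at $0$. Also, $\psi(k)-e^{-\nu_i|k|^2}$ vanishes at $k=0$, so it is a sum of terms $k_j\mathsf m_j(k)$ with $\mathsf m_j$ in the Schwartz class. Therefore $f_0-g(0)-g_1^{\rm l}(0)$ is a finite sum of terms
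\[
\P_0^\perp\mathsf m(D)\tilde f_\ini,\qquad\partial_j\mathsf m(D)\tilde f_\ini,\qquad\partial_jw,
\]
where $\mathsf m$ is a Schwartz function with values in $\mathscr L(E)$ and $\|w\|_{W^{3,p/2}_xE}\lesssim1$.

Proposition~\ref{A} with $r=p/2$ gives $U\partial_jw\prec T^{\frac12-\frac6p}$. In the other two terms we insert
\[
\tilde f_\ini=e^{T\Delta}\tilde f_\ini-\Delta\int_0^Te^{t'\Delta}\tilde f_\ini\,\d t'.
\]
The $L^p_xE$ norms of $e^{T\Delta}\tilde f_\ini$ and of the integral are $O(T^{-\frac12+\frac3{2p}})$ and $O(T^{\frac12+\frac3{2p}})$. The operator $\mathsf m(D)$ maps $L^p_x$ to $W^{5,p}_x$. Proposition~\ref{A}, with $r=p$ and $n+m=1$ or $3$, shows that both contributions are $\prec T^{-\frac3{2p}}$.

\subsection{Contribution of the remainder $\mathcal R$}\label{s:rem}
By \eqref{NSF}, $\partial_tg$ is a linear function of $\nabla^2g$ and $\nabla\mathsf q$. So the source defining $\mathcal R$ is a sum of terms $\partial^nS$ of three kinds. We apply Proposition~\ref{A} and \eqref{gq} to each.
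\begin{itemize}[leftmargin=*]
\item[--] $S$ is linear in $g$ and $n+m=3$. With $r=p$, the contribution is $\prec T^{-\frac12-\frac3p}\,T^{\frac12+\frac3{2p}}=T^{-\frac3{2p}}$.
\item[--] $S$ is linear in $\mathsf q$ and $n+m=2$. With $r=p/2$, the contribution is $\prec T^{-\frac6p}\,T^{\frac3p}=T^{-\frac3p}$.
\item[--] $S=\Gamma(b,b)-\Gamma(g,g)$, $n=0$ and $m=1$. On $I_{T'}$ we have $\|S\|_{p/2,T'}\lesssim T'^{-\frac32+\frac3p}$. The sum $\sum T'^{-\frac12+\frac3p}$ converges, so the contribution is $\prec T^{\frac12-\frac6p}$.
\end{itemize}
The terms coming from $\P_0^\perp(v\cdot\nabla g_1)$ take values in $E_-$ by \eqref{coer}, which is allowed because they are microscopic.

\subsection{Contribution of the radiated sound $\mathcal W$}
This is the term that requires $p<9$. For $T\le2$, Proposition~\ref{A} applies directly. Let $T\ge4$. Take a smooth function $\varphi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write
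\[
g_1^{\rm q}=y_1+y_2,\qquad y_1(t)=\varphi(tT^{-\frac12})\,g_1^{\rm q}(t).
\]
The function $\partial_ty_2$ vanishes for $t\le T^{1/2}$, and $\|\partial_ty_2\|_{p/2,T'}\lesssim T'^{-2+\frac3p}$ on $I_{T'}$. Proposition~\ref{A} with $n=m=0$ gives
\[
U*\partial_ty_2\prec T^{1-\frac6p}\,T^{-\frac12+\frac3{2p}}=T^{\frac12-\frac9{2p}}.
\]
The function $y_1$ vanishes on $I_T$. So on $I_T$ an integration by parts gives
\[
U(t)y_1(0)+U*\partial_ty_1=U*(Ly_1-v\cdot\nabla y_1).
\]
Both terms on the right have $n+m=1$ and are supported in $t\le2T^{1/2}$. Their contribution is $\prec T^{\frac12-\frac6p}\,T^{\frac3{2p}}=T^{\frac12-\frac9{2p}}$. This proves Proposition~\ref{source}. \qed

\section{Acoustic focusing: proof of Proposition~\ref{focus}}\label{s:focus}

Implicit constants may now depend on $M$. Recall that $R=\eps^{-2}$ and $\sigma=\kappa/10$, and note that $\frac12-\frac3p>\frac16$.

\subsection{The data and the background}
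We introduce the frequency $\zeta$ of the sound, the frequency $\xi$ of the flow, and its amplitude $\mathsf u$:
\[
\zeta=\eps^{1+\kappa},\qquad\xi=\zeta^{\frac12},\qquad\mathsf u^2=\frac{M\eps}{\zeta R}=M\eps^{2-\kappa}.
\]
Take $\phi\in C_c^\infty(0,\infty)$ equal to $1$ on $[c,2c]$, and set
\begin{gather*}
a(x)=\phi(|x|/R)\,(2+\cos\zeta|x|)^{\frac12},\qquad \tilde a=\psi(D/\eps)a,\\
u_0=\mathsf u\,\xi^{-1}(-\partial_2,\partial_1,0)\big(\tilde a\sin\xi x_1\big).
\end{gather*}
We have $\|\nabla^ja\|_{L^r}\lesssim\zeta^jR^{3/r}$. Since $\zeta/\eps=\eps^\kappa$, the difference $a-\tilde a$ is $O(\eps^\infty)$ in every Sobolev norm. The Fourier support of $u_0$ lies within distance $O(\eps)$ of $\pm\xi e_1$. Hence
\[
\|u_0\|_{\dot B^{-1+3/p}_{p,1}}\lesssim\mathsf u\,R^{\frac3p}\xi^{-1+\frac3p}\lesssim\eps^{\frac12-\frac9{2p}-\kappa}=\eps^{9\kappa}.
\]

Let $g=(e^{\nu_1t\Delta}u_0)\cdot v\mu^{1/2}$ and $b_1=g+L^{-1}(v\cdot\nabla g)$. For $2\le r\le\infty$,
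\begin{equation}\label{b1}
\|\partial_t^i\nabla^jb_1\|_{L^r_xE_+}\lesssim\mathsf u\,R^{\frac3r}\xi^{2i+j}e^{-\nu_1\zeta t/2}.
\end{equation}
This implies \eqref{adm3} with $\beta\lesssim\eps^{9\kappa}$, which proves (1). Now $b_1$ is the background of Section~\ref{s:source} with the quadratic terms deleted. The estimates of the linear terms in Sections~\ref{s:data} and~\ref{s:rem} did not use $p<9$. They bound the $Y_T$ and $Z_T$ norms of $Uf_0-b_1$ by $C\eps^{9\kappa}T^{-\frac3{2p}+\sigma}$, so
\begin{equation}\label{lin}
\|Uf_0-b_1\|_\X\lesssim\eps^{9\kappa}.
\end{equation}

On the Fourier support of $u_0$ one has $|k|^2=\zeta(1+O(\eps/\xi))$. Therefore
\[
b_1=\mathsf u\,e^{-\nu_1\zeta t}a\cos(\xi x_1)\,v_2\mu^{\frac12}+b',
\]
where $b'$ satisfies \eqref{b1} with an extra factor $\eps/\xi$. Set $\Gamma_0=\Gamma(v_2\mu^{1/2},v_2\mu^{1/2})=-\frac12L\mathbf A_{22}$. We obtain $\Gamma(b_1,b_1)=S_0+\partial_1S_1+S_2$, with
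\[
S_0=\tfrac12\mathsf u^2e^{-2\nu_1\zeta t}a^2\,\Gamma_0,\qquad S_1=(2\xi)^{-1}\sin(2\xi x_1)\,S_0 .
\]
The three sources are microscopic, and
\[
\|\nabla^jS_i\|_{L^p_xE_-}\lesssim\alpha_i\,\mathsf u^2R^{\frac3p}\xi^je^{-\nu_1\zeta t},\qquad(\alpha_0,\alpha_1,\alpha_2)=(1,\xi^{-1},\eps\xi^{-1}).
\]
We define $W=U*S_0$.

We apply Proposition~\ref{A} with $r=p$ and $m=1$. The sum over $T'$ there is at most a constant times $\alpha_i\mathsf u^2R^{3/p}\min(T,\zeta^{-1})$. We also have $\mathsf u^2R^{1/2}\zeta^{-1}=M\eps^{-2\kappa}$ and $T^{3\sigma}\lesssim\eps^{-\kappa}$. It follows that
\begin{equation}\label{WX}
\|W\|_\X\lesssim\eps^{-3\kappa},\qquad
\|\Psi[b_1,b_1]-W\|_\X\lesssim\eps^{-3\kappa}\big((R\zeta)^{\frac3p-\frac12}+\eps\xi^{-1}\big)\lesssim\eps^{\kappa}.
\end{equation}
By Proposition~\ref{bil}(2),
\begin{equation}\label{bW}
\|\Psi[b_1,W]\|_\X\lesssim\eps^{6\kappa}.
\end{equation}

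\subsection{Upper bounds on the wave}
The Fourier transform of $\phi^2(|x|/R)\cos\zeta|x|$ is
\begin{equation}\label{Sig}
\frac{2\pi}{|k|}\big(\Sigma(|k|-\zeta)+\Sigma(|k|+\zeta)\big),\qquad\Sigma(\tau)=\int_0^\infty\phi^2(\varrho/R)\,\varrho\sin(\tau\varrho)\,\d\varrho .
\end{equation}
The function $\Sigma$ is $R^2$ times an odd Schwartz function of $R\tau$. So for every $N$,
\[
|\widehat{a^2}(k)|\lesssim R^3\la Rk\ra^{-N}+R^2\zeta^{-1}\la R(|k|-\zeta)\ra^{-N}=:w(k).
\]
Applying \eqref{sharp} and the energy estimate on unit time intervals, we see that $\widehat U^\sharp\Gamma_0$ is bounded in $L^1_tE_+$. Together with \eqref{gain}, this gives
\begin{equation}\label{What}
\|\widehat W(t,k)\|_{E_+}\lesssim\mathsf u^2(1+|k|/\zeta)\,w(k).
\end{equation}
Since $\mathsf u^2\zeta R=M\eps$, we deduce that
\begin{equation}\label{Wb}
\|\nabla^jW(t)\|_{L^\infty_xE_+}\lesssim\eps\zeta^j,\qquad\|\nabla^jW(t)\|_{L^4_xE_+}\lesssim\eps\zeta^{j-\frac34}.
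\end{equation}
The first bound follows by integrating \eqref{What}. For the second, suppose $\|\hat h\|_{E_+}\le\mathsf w$ with $\mathsf w$ radial. By Plancherel's theorem applied to $\|h\|_{E_+}^2$, we have $\|h\|_{L^4_xE_+}\lesssim\|\mathcal F^{-1}\mathsf w\|_{L^4}$. Moreover
\[
|\mathcal F^{-1}\mathsf w(x)|\lesssim\int\mathsf w(k)\min\Big(1,\frac1{|k||x|}\Big)\d k,\qquad\text{so}\qquad\|\mathcal F^{-1}\mathsf w\|_{L^4}\lesssim\int\mathsf w(k)|k|^{-\frac34}\,\d k .
\]

The function $W$ is the time convolution of $e^{-2\nu_1\zeta t}$ with $U(t)S_0(0)$, and $S_0(0)$ is supported in a ball of radius $O(R)$. By Lemma~\ref{energy} and Sobolev's inequality, $\|\nabla^jW(t,x)\|_{E_+}\lesssim e^{-c_2|x|/2}$ for $t\le2R$ and $|x|\ge C_0R$. The ball of radius $C_0R$ meets $O((R/T)^3)$ cubes of $\mathcal K_T$, and $T^{1/2}\zeta\lesssim1$. So \eqref{Wb} gives
\[
\|W\|_{G_T}\lesssim\eps\,T^{\frac12}(R/T)^{\frac3p}\lesssim(T/R)^{\frac16}.
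\]
This proves (2).

Next we estimate $V=\Psi[W,W]$. By \eqref{Wb},
\[
\|\nabla^j\Gamma(W,W)\|_{L^2_xE_-}\lesssim\eps^2\zeta^{j-\frac32}.
\]
Since $\ell^2\subset\ell^{p/2}$, Proposition~\ref{B} gives $\|V\|_{Y_T}\lesssim\eps^2\zeta^{-3/2}\le\eps^{1/3}$. By \eqref{sharp}, \eqref{gain} and Plancherel's theorem,
\[
\|\nabla^jV\|_{L^2(I_T;L^2_xE_+)}\lesssim(1+T\zeta)\,T^{\frac12}\eps^2\zeta^{j-\frac32}.
\]
We use Sobolev's inequality on cubes of side comparable to $l=\min(T,\zeta^{-1})$, and sum in $\ell^2\subset\ell^p$. This gives
\[
\|V\|_{Z_T}\lesssim l^{-\frac32}(1+T\zeta)\,T^{\frac12}\eps^2\zeta^{-\frac32}\lesssim\eps^2\zeta^{-\frac32}+R^{\frac32}\eps^2\zeta\lesssim\eps^\kappa .
\]
Hence $\|V\|_\X\lesssim\eps^{\kappa/2}$. Finally
\[
\mathcal S=(Uf_0-b_1)+(\Psi[b_1,b_1]-W)+2\Psi[b_1,W]+V,
\]
so (3) follows from \eqref{lin}, \eqref{WX} and \eqref{bW}.

\subsection{The pressure at the focus}
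Let $\varpi[h]=\la h,\frac{|v|^2}3\mu^{1/2}\ra$, which equals $\rho+\theta$ in the notation \eqref{P0}. This functional vanishes on the range of $\mathcal P_\sw$ at $|k|=0$. By \eqref{gain}, $\varpi[\widehat U^\sw\Gamma_0]=O(|k|^2)$.

Let $y=-\frac12\mathbf A_{22}$, so that $\Gamma_0=\widehat\Lambda y+i(v\cdot k)y$. Then $\mathcal P_\pm\Gamma_0=\mathcal P_\pm\P_0(i(v\cdot k)y)+O(|k|^2)$. The element $\P_0(i(v\cdot k)y)$ has $\rho=\theta=0$ and $u=-i(k_2e_2-k/3)$. At leading order it evolves under the acoustic system $\partial_t\varpi=-ic^2k\cdot u$, $\partial_tu=-ik\varpi$. With $\mathsf n=k/|k|$, we obtain
\[
\varpi[\widehat U(t,k)\Gamma_0]=-c|k|\big(\mathsf n_2^2-\tfrac13\big)\sin(c|k|t)+O\big(|k|^2+t|k|^3+e^{-c_0t}\big).
\]
We convolve this with $e^{-2\nu_1\zeta t}$ and use $R\zeta^2=\eps^{2\kappa}$. For $t\in[R,2R]$ and $|k|\le2\zeta$,
\[
\varpi[\widehat W(t,k)]=-\frac c2\,\mathsf u^2\,\widehat{a^2}(k)\Big(|k|\big(\mathsf n_2^2-\tfrac13\big)\operatorname{Im}\frac{e^{ic|k|t}}{2\nu_1\zeta+ic|k|}+O(\eps^{2\kappa})\Big).
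\]

We now invert the Fourier transform at points with $|x|\lesssim\zeta^{-1}$. By \eqref{What}, the frequencies outside $\zeta/2\le|k|\le2\zeta$ contribute $O(\mathsf u^2)=o(\eps)$. In that shell, only the term $\Sigma(|k|-\zeta)$ of \eqref{Sig} matters. It is concentrated where $|k|-\zeta=O(1/R)$. Since $R\zeta\to\infty$, we may replace $|k|$ with $\zeta$ everywhere except in $\Sigma$ and in the phase $e^{ic|k|t}$, at the cost of an error $o(\eps)$. Fourier inversion gives
\[
\int_\R e^{ict\tau}\Sigma(\tau)\,\d\tau=i\pi ct\,\phi^2(ct/R)=i\pi ct .
\]
Therefore, with an absolute constant $C_1\ne0$,
\[
\varpi[W](t,x)=C_1M\eps\,\frac tR\;\mathcal J(\zeta x)\operatorname{Re}\frac{e^{ic\zeta t}}{2\nu_1+ic}+o(\eps),\qquad
\mathcal J(z)=\int_{\mathbb S^2}\big(\mathsf n_2^2-\tfrac13\big)e^{iz\cdot\mathsf n}\,\d\mathsf n .
\]
Choose $z_0$ with $\mathcal J(z_0)\ne0$ and let $x_0=z_0/\zeta$. Since $\zeta/\eps\to0$, we have $\mathcal J(\zeta x)\to\mathcal J(z_0)$ uniformly on $B(x_0,1/\eps)$. The interval $[R,2R]$ contains many periods of $e^{ic\zeta t}$. So the quadratic mean of $\varpi[W]$ over $[R,2R]\times B(x_0,1/\eps)$ is at least a fixed multiple of $M\eps$. On this set $b_1=O(\eps^\infty)$ by \eqref{b1}. The set has measure comparable to $\eps^{-5}$, which proves (4). \qed

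\appendix
\section{Energy estimates}\label{s:app}

Let $\partial_th=\Lambda h+S$ with $\P_0S=0$. Let $\Theta(x)$ be a Lipschitz function with $|\nabla\Theta|\le c_2$. We multiply the equation by $e^{2\Theta}h$; this is justified by mollification in $x$, since $v$ maps $E_+$ to $E_-$. The transport term contributes
\[
\iint(v\cdot\nabla\Theta)e^{2\Theta}h^2\,\d x\,\d v\lesssim\|\nabla\Theta\|_\infty\big(\|e^\Theta\P_0^\perp h\|^2_{L^2_xE_+}+\|e^\Theta h\|^2_{L^2_xE}\big),
\]
by \eqref{coer}. If $c_2$ is small, the first term is absorbed by the dissipation. Thus, for some $c_4>0$,
\begin{equation}\label{wen}
\frac{\d}{\d t}\|e^\Theta h\|^2_{L^2_xE}+c_4\|e^\Theta\P_0^\perp h\|^2_{L^2_xE_+}\le C\|\nabla\Theta\|_\infty\|e^\Theta h\|^2_{L^2_xE}+C\|e^\Theta S\|^2_{L^2_xE_-}.
\end{equation}
Lemma~\ref{energy} follows by taking $\Theta=0$, and then $\Theta=c_2\min(\mathrm{dist}(x,A),d)$ together with Gronwall's lemma.

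\begin{lem}\label{uniq}
There is $\eta_1>0$ such that two solutions $f,\tilde f\in\mathcal U$ of \eqref{duh} with the same datum coincide whenever $\|f\|_{L^\infty_{t,x}E}\le\eta_1$.
\end{lem}

\begin{proof}
The difference $h=f-\tilde f$ has the microscopic source $S=\Gamma(f,h)+\Gamma(h,\tilde f)$. Let $J$ be an interval of length at most $1$, with $h=0$ at its left end. Let $\mathcal H$ be the supremum, over the unit cubes $K$, of the norm of $h$ in $L^\infty(J;L^2(K;E))\cap L^2(J\times K;E_+)$. We apply \eqref{wen} with $\Theta=-c_2|x-x_1|$ and take the supremum over $x_1$. By \eqref{tri},
\[
\mathcal H\lesssim\Big(\eta_1+\sup_K\|\tilde f\|_{L^2(J;L^\infty(K;E_+))}\Big)\mathcal H .
\]
Since $\tilde f\in\mathcal U$, the supremum tends to zero with $|J|$, uniformly on bounded time intervals. So $\mathcal H=0$ if $\eta_1$ and $|J|$ are small, and we iterate.
\end{proof}

\end{document}
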